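\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ot}{\otimes}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SEP}{\mathrm{SEP}}
\newcommand{\DPS}{\mathrm{DPS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The DPS hierarchy approximates separable states in trace distance at a subpolynomial level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast the Doherty--Parrilo--Spedalieri (DPS) hierarchy approaches the separable states on $\C^n\ot\C^n$ in trace distance. We prove that level $n^{o(1)}$ suffices for every fixed accuracy. The best earlier bound for such hierarchies was of order $\sqrt n$, and this order is necessary if the partial transpose conditions are dropped. It follows that every entanglement witness, after a small constant shift, has a sum-of-squares certificate of degree $n^{o(1)}$. It also follows that the separable states have semidefinite outer approximations of size $2^{n^{o(1)}}$. The proof is a rounding argument that repeatedly compresses a pseudo-distribution along the flat directions of the objective.
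\end{abstract}

\tableofcontents

\section{Introduction}

A state of two $n$-dimensional quantum systems is a positive semidefinite matrix $\rho$ of trace one on $\C^n\ot\C^n$. It is \emph{separable} if it lies in the cone
\[
\SEP_n=\operatorname{cone}\{xx^*\ot yy^*: x,y\in\C^n\},
\]
and \emph{entangled} otherwise. The standard outer approximations of this cone are the cones $\DPS^{(t)}_n$ of Doherty, Parrilo and Spedalieri \cite{DPS}. A matrix belongs to $\DPS^{(t)}_n$ if it is the marginal of a matrix on $\C^n\ot S^t(\C^n)$ that is positive semidefinite and stays so after transposing any number of the last $t$ registers.

Level $t$ is a semidefinite program with matrices of size $n^{t+1}$. Britz and Laurent \cite{BL} show how symmetry of the state reduces this size. The other factor in the cost is the level one has to reach. We study this level for a fixed accuracy in trace norm, the norm that governs distinguishability by arbitrary measurements.

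\subsubsection*{Upper bounds on the level}

The de Finetti theorem of Christandl, K\"onig, Mitchison and Renner \cite{CKMR} shows that level $O(n)$ suffices. Navascu\'es, Owari and Plenio \cite{NOP} and Fang and Fawzi \cite{FF} improve the dependence on the accuracy. Level $O(\log n)$ suffices against one-way LOCC measurements \cite{BCY}, but this says little about the trace norm.

Barak, Kothari and Steurer \cite{BKS} reach sum-of-squares degree $\widetilde O(\sqrt n)$ for measurements that accept some product state with certainty; see \cite{AHR,JWX2} for sharper versions. Jeronimo, Wu and Xu \cite{JWX} prove that two-sided symmetric extensions of order $O(\sqrt n)$ suffice for all measurements.

\subsubsection*{Lower bounds}

Without partial transposes, order $\sqrt n$ is necessary \cite{CKMR,JWX}. Likewise, a quantum channel whose image approximates the separable states to a small constant error needs $\Omega(\sqrt n)$ input qubits \cite{Bos}. With partial transposes, the known lower bound on the level is about $\log n$ \cite{HNW}. Gharibian, Hecht and Rudolph \cite{GHR} ask whether all semidefinite approximations with small constant error have size exponential in a power of $n$.

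\subsubsection*{Our contributions and organization of the paper}

We show that no fixed power of $n$ is needed for the DPS level.

\begin{theorem}\label{main}
For all $\alpha,\eps>0$ there is $n_0$ such that the following holds for $n\ge n_0$ and $t\ge n^\alpha$. For every state $\rho\in\DPS^{(t)}_n$ there is a separable state $\sigma$ with $\|\rho-\sigma\|_1\le\eps$.
\end{theorem}

\begin{corollary}\label{cor}
Fix $\eps>0$. There is a level $t=n^{o(1)}$ with the following properties.
\begin{itemize}
\item[(i)] If $M\in\SEP_n^*$ and $\|M\|\le1$, then $\|y\|^{2(t-1)}\la M+\eps I,xx^*\ot yy^*\ra$ is a sum of squares of Hermitian polynomials.
\item[(ii)] The states in $\DPS^{(t)}_n$ form a set with a semidefinite representation of size $2^{n^{o(1)}}$. It contains all separable states and lies within trace distance $\eps$ of them.
\item[(iii)] Suppose a state $\rho\in\DPS^{(t)}_n$ is Bose symmetric, or is invariant under a group of local unitaries, as are the diagonal unitary invariant states of \cite{BL}. Then it is within $\eps$ of a separable state with the same symmetry.
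\end{itemize}
\end{corollary}

Part (ii) answers the question of \cite{GHR} in the negative. Solving the semidefinite program also decides separability up to a fixed trace distance in time $2^{n^{o(1)}}$.

We view a feasible point of the hierarchy as a pseudo-random unit vector $\psi$. We try to increase the objective minus a small multiple of the length of $\psi$ in a fixed code. At a stationary point there are two cases. If the Hessian has few flat directions, an entropy argument places $\psi$ near a fixed subspace of dimension $n^\beta$, where the usual de Finetti theorem applies. If it has many, one of them has constant overlap with a fixed subspace that is very small for the code. Moving in that direction and updating the code gains a constant, so this happens a bounded number of times.

Section~\ref{prelim} sets up a calculus for pseudo-random matrices. Section~\ref{response} contains the entropy argument. Section~\ref{advice} turns tests that use auxiliary vectors into fixed subspaces, and Section~\ref{compress} finds the compressible direction. Section~\ref{proof} completes the proof.

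Several tools are borrowed. We use reweighting as in \cite{BKS}, conditioning as in \cite{BRS}, the chain rule for conditional mutual information as in \cite{BCY}, and rotated Petz maps as in \cite{JRSWW}. Our encoded matrices are a variant of the block encodings of \cite{GSLW}. The spectral estimate in Section~\ref{compress} is modelled on proofs of absence of atoms in free probability \cite{MSW}.

\section{Preliminaries and background results}\label{prelim}

\subsection{Notation and entropy}

Let $H=\C^n$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Frobenius norm, and we omit identity factors. For $Q$ acting on $A\ot E$ and $\Phi\in E$, put $\la Q\ra_\Phi=(I\ot\Phi^*)Q(I\ot\Phi)$.

Throughout, $n$ is large and $a\lesssim b$ means $a\le b(\log n)^{O(1)}$. Implied constants depend only on fixed parameters such as $\alpha$ and $\eps$, except that those in the exponents $n^{O(\beta)}$ and $n^{O(\eta)}$ are absolute.

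Entropies are in nats. For a state $\rho$ on $A\ot E$ and $Y\succ0$, data processing gives
\begin{equation}\label{dp}
S(A|E)\le\Tr\rho\,(\log\Tr_AY-\log Y).
\end{equation}
A \emph{code} is a matrix $X\succ0$ on $A\ot E$ with $\Tr_AX\preceq I$. It satisfies $X\preceq(\dim A)I$ and $S(A|E)\le-\Tr\rho\log X$.

\begin{lemma}\label{code}
If $Y\succ0$ and $\Tr_AY$ has condition number at most $e^b$, there is a code $X$ with
\[
-\log X\preceq\log\Tr_AY-\log Y+\log(b+2)+1 .
\]
\end{lemma}

\begin{proof}
Round the eigenvalues of $\Tr_AY$ up to powers of $e$ to get $Y_0$. Let $\mathcal P$ be the pinching by its at most $b+2$ spectral projectors, and take $X=Y_0^{-1}\mathcal P(Y)$. The bound follows from $Y\preceq(b+2)\mathcal P(Y)$ and operator monotonicity of the logarithm.
\end{proof}

Let $\rho\succ0$ be a state on $ABC$ and let $\operatorname{Re}z=1/2$. Define isometries from $BC$ to $\bar AABC$, with $\bar A$ a copy of $A$, by
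\[
V_zx=\rho_{ABC}^{z}\rho_{BC}^{-z}\sum_ie_i\ot e_i\ot x,\qquad
V'_zx=\rho_{AC}^{z}\rho_{C}^{-z}\sum_ie_i\ot e_i\ot x .
\]
Then $\Tr_{\bar A}V_z\rho_{BC}V_z^*=\rho_{ABC}$, and $V_z'$ acts trivially on $B$.

\begin{lemma}\label{petz}
For a probability measure on the line $\operatorname{Re}z=1/2$ that does not depend on $\rho$, the mean of $\|(V_z-V'_z)\rho_{BC}^{1/2}\|_2^2$ is at most $I(A:B|C)$.
\end{lemma}

\begin{proof}
The function $f(z)=\Tr(\rho_{ABC}^{1-z}\rho_{AC}^z\rho_C^{-z}\rho_{BC}^z)$ is bounded and analytic on the strip $0\le\operatorname{Re}z\le1/2$. We have $f(0)=1$ and $f'(0)=-I(A:B|C)$. On the left boundary $|f|\le1$. On the right boundary, $2-2\operatorname{Re}f$ is the squared norm in the statement.

So $1-f(s)$ has real part at least the integral of $1-\operatorname{Re}f$ against the harmonic measure of the right boundary seen from $s\in(0,1/2)$. That measure has mass $2s$. Divide by $s$ and let $s\to0$.
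\end{proof}

A \emph{Gaussian matrix} is a GUE matrix $G$ normalized by $\E\Tr(GX)\Tr(GY)=\Tr XY$. If $Q$ is Hermitian on $A\ot E$ and $\Tr_AQ^2\preceq rI$, the tail bound for matrix Gaussian series \cite[Theorem 4.1]{Tropp} gives
\begin{equation}\label{tropp}
\Pr\big(\|\Tr_A(QG)\|\ge x\sqrt r\big)\le2(\dim E)\,e^{-x^2/2}.
\end{equation}

\subsection{Derivations and pseudo-expectations}

Our variables are the real coordinates of one unit vector and finitely many bounded scalars. A \emph{system} is a finite set of polynomial inequalities in them, where an equation counts as two inequalities. Matrices and vectors have polynomial entries unless they are called \emph{constant}. A matrix is \emph{simple} if its degree, the logarithm of its dimensions and the logarithm of its coefficient norm are all $\lesssim1$. Here the coefficient norm $|\cdot|$ is the sum of the moduli of all coefficients.

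A \emph{derivation of cost $D$} of $X\succeq0$ is an identity $X=\sum_j\pi_jY_jY_j^*$, where each $\pi_j$ is a product of constraints, all terms have degree at most $D$, and $\sum_j|\pi_j||Y_j|^2\le2^D$.

Fix $\alpha>0$. From now on, \emph{an inequality between non-constant quantities means that it has a derivation of cost at most $n^{\alpha/2}$}. In particular $\|X\|\le s$ means $X^*X\preceq s^2I$. We use the following standard facts.
\begin{itemize}
\item Derivable inequalities are closed under sums, averages, congruences, tensor products, transposes and partial traces. Hence $\Tr XY\ge0$ for $X,Y\succeq0$.
\item If $X\succeq0$, then $X\preceq(\Tr X)I$, by Lagrange's identity.
\item Cauchy--Schwarz, the triangle inequality and submultiplicativity are derivable. The bound $\|X\|\le1$ gives $\|X^*\|\le1$, because $I-XX^*=(I-XX^*)^2+X(I-X^*X)X^*$.
\item If $aI\preceq X\preceq bI$ and a polynomial $p$ is nonnegative on $[a,b]$, then $p(X)\succeq0$, by the Markov--Luk\'acs theorem.
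\end{itemize}
All derivations below have cost $n^{O(\beta)}$ or $n^{O(\eta)}$, and $\beta,\eta$ are always taken small compared with $\alpha$.

A system is \emph{consistent} if, for some $D\gtrsim n^\alpha$, there is a linear functional $L$ with $L(1)=1$ and $L(f)>-1$ whenever $f\ge0$ has a derivation of cost $D$. We call $L$ a \emph{pseudo-expectation} for the system. By scaling, it respects derivable inequalities up to errors $2^{-D/2}$, which we omit. The phrase ``we may assume'' means passing to a larger consistent system by the following rules.

\begin{lemma}\label{rules}
Consider a consistent system with pseudo-expectation $L$. Let $f$ be a simple real scalar, let $1>\eps\gtrsim1$, and let $s>0$ satisfy $|\log s|\lesssim1$.
\begin{itemize}
\item[(R1)] We may assume one of $f\ge0$ and $f\le0$. This decreases $D$ by a constant factor.
\item[(R2)] If $f\ge0$ and $L(f)\ge s$, we may assume $f\ge(1-\eps)s$.
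\item[(R3)] If $f\ge s$, we may add a variable $u$ with $u^2f=1$. Thus a simple vector of squared norm at least $s$ can be normalized.
\item[(R4)] Let $F$ be simple on $H$ with $0\preceq F\preceq I$. Let $s>\eps$ and $p=\lceil2\eps^{-1}\log n\rceil$. If $L(\Tr F^{2p})\ge s^{2p}/n$, we may assume $v^*Fv\ge s-2\eps$ for a simple unit vector $v$.
\end{itemize}
\end{lemma}

\begin{proof}
By convex separation, a pseudo-expectation exists exactly when $-1\ge0$ has no derivation of cost $D$.

(R1) If $-1=a+fb=a'-fb'$, then $-1=a+a'+aa'+f^2bb'$.

(R2) Scale so that $s=1$, and put $L'(g)=L(f^{2j}g)/L(f^{2j})$. The inequality $x^{2j}\ge1+2j(x-1)$ gives $L(f^{2j})\ge1$. For $x\ge0$ we have $x^{2j}(x-1+\eps)\ge-(1-\eps)^{2j}$. A derivation of cost $D'$ in the new system has the form $a+(f-1+\eps)b$, and $\log L(b)\lesssim D'$ since the variables are bounded. So $L'$ is a pseudo-expectation for a suitable $j\lesssim D'$ and $D'\gtrsim D$.

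(R3) In a derivation of $-1\ge0$ that uses $u$, take the part even in $u$, substitute $u^2=1/f$ and clear denominators. This derives $-f^j\ge0$ for some $j$ bounded by the cost, which contradicts $f^j\ge s^j$.

(R4) Some basis vector has $L\|F^pe_i\|^2\ge s^{2p}/n^2$. Apply (R2) and normalize $F^pe_i$ to get $v$. Now use $x^{2p}(x-s+\eps)\ge-(s-\eps)^{2p}\ge-s^{2p}n^{-4}$ on $[0,1]$.
\end{proof}

We may use (R1) a total of $O(\log\log n)$ times. So binary search can choose among $\lesssim1$ alternatives. The other rules will be used a bounded number of times.

\begin{lemma}[Conditioning]\label{pin}
Let $\omega\succeq0$ act on $E$ with $\Tr\omega=1$. Let $Q$ be constant and Hermitian on $A\ot E$ with $\Tr_AQ^2\preceq rI$, and put $K=\Tr_E(Q\omega)$. Suppose $\deg\omega$, $\log|\omega|$, $q=\log\dim E$ and $1/\eps$ are at most $n^{\alpha/100}$. Then $L$ is an average of pseudo-expectations $L'$ for the same system, such that the average of $L'\|K-L'(K)\|_2^2$ is $O(\eps^2r)$.
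\end{lemma}

\begin{proof}
Suppose $L\|K-L(K)\|_2^2>\eps^2r$. Put $O=r^{-1/2}\Tr_A(QG)$ and $o=\Tr O\omega$ for a Gaussian matrix $G$. The variance of $o$ under $L$ has mean above $\eps^2$ and is at most $\|O\|^2$. By \eqref{tropp}, some $G$ gives variance at least $\eps^2/2$ and $\|O\|\le b=O(\sqrt{q+\log(1/\eps)})$.

Split $L$ into its two reweightings by $1\pm(o-L(o))/2b$. The state $L(\omega)$ moves by at least $\eps^2/4b^2$ in trace norm. By Pinsker's inequality its entropy drops on average by $\Omega(\eps^4/b^4)$. So the expected number of splittings is $O(qb^4/\eps^4)$. Stop after $\eps^{-2}$ times as many, and use $\|K\|_2^2\le r$ on the unfinished branches.
\end{proof}

\subsection{Encoded matrices and filters}

A \emph{step at $[a,b]$} is a polynomial with values in $[0,1]$ on the relevant interval, within $\zeta$ of $0$ left of $a$ and within $\zeta$ of $1$ right of $b$. We take $\log(1/\zeta)\lesssim1$ so large that $\zeta$ is smaller than a high inverse power of $n$ and of the dimension of the space concerned. Terms of order $\zeta$ are omitted. When the interval has length $\lesssim1$ and $b-a\gtrsim1$, a step has degree $\lesssim1$. \emph{Bumps} are the analogous approximations to indicators of intervals.

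A matrix $K$ is \emph{encoded} if $K=\la Q\ra_\Phi$ with $\Phi$ a simple unit vector, called the \emph{advice}, and $Q$ a simple constant matrix with $\|Q\|\lesssim1$. Simple unit vectors are encoded, using the advice $(\Phi\oplus1)/\sqrt2$. Encoded matrices are closed under adjoints and under bounded numbers of sums, products and tensor products.

Let $\bar Q=\frac1\ell\sum_jQ_j$, where $Q_j$ uses the $j$-th of $\ell$ copies of the advice, and let $J=I\ot\Phi^{\ot\ell}$. Then
\begin{equation}\label{avg}
\|\bar QJ-JK\|\le\frac{\|Q\|}{\sqrt\ell},\qquad
\|f(\bar Q)J-Jf(K)\|\le\frac{2(\deg f)^3}{\sqrt\ell}.
\end{equation}
The first bound holds because the $\ell$ error terms are orthogonal. The second holds for Hermitian $Q$ and $|f|\le1$ on $[-\|Q\|,\|Q\|]$, by expanding $f$ in Chebyshev polynomials.

A \emph{filter of size $m$} is a pair $(K,W)$ of simple matrices, with $K$ encoded, such that
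\[
0\preceq K,W\preceq I,\qquad WK=K,\qquad\Tr K^2\ge m,\qquad\Tr W^2=O(m).
\]
It replaces a subspace of dimension $m$. The tensor product of two filters is a filter.

\begin{lemma}\label{filter}
Let $B$ be encoded and Hermitian, and let $\gamma,\eps\gtrsim1$. Let $f$ be a step at $[a,b]$ and $f^+$ a step at $[a-2\gamma,a-\gamma]$. If $\Tr f(B)\ge m_0\ge1$, we may assume there is a filter of size $m\ge m_0/2$ with $\|(I-f^+(B))W\|\le\eps$.
\end{lemma}

\begin{proof}
Let $B$ act on a space of dimension $e^q$. Let $f_0=f$, and let $f_1,f_2,\dots$ be $O(q)$ steps at consecutive subintervals of $[a-\gamma,a]$, ordered so that $f_{i+1}f_i=f_i$. By binary search we may assume $\Tr f_i(B)\ge2m$ and $\Tr f_{i+2}(B)\le8m$, for some $i$ and $m=2^{i-1}m_0$.

By \eqref{avg}, the matrix $K_1=\la f_{i+1}(\bar Q)\ra$ is within any prescribed $\eps'\gtrsim1$ of $f_{i+1}(B)$. Let $W$ be a step of $K_1$ at $[1/4,1/2]$. Let $K=K_1^j$, where $j\lesssim1$ makes $2^{-j}$ negligible. Then $WK=K$, and $K$ is encoded by a product of $j$ contractions. For small $\eps'$,
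\[
\Tr K^2\ge\Tr f_i(B)\big(I-2j(I-K_1)\big)\ge m .
\]
Write $W=K_1S$, with $S$ a polynomial in $K_1$ and $S^2\preceq16W^2$. Since $\|(I-f_{i+2}(B))K_1\|\le\eps'$, we get $\|W\|_2\le\|f_{i+2}(B)\|_2+4\eps'\|W\|_2$. Similarly $\|(I-f^+(B))W\|\le4\eps'$.
\end{proof}

\section{Fixed subspaces and linear response}\label{response}

We show that a pseudo-random subspace cut out by encoded equations either lies in a constant subspace of similar dimension, or can be deformed in many directions.

Fix a consistent system and its pseudo-expectation $L$. A vector $x\in H\ot\mathcal F$ is \emph{$(s,\delta)$-thin} if $x=(X\ot I)x'+x''$, where $X$ is simple and
\[
\|X\|\lesssim1,\qquad\|X\|_2^2\lesssim s,\qquad L\|x'\|^2\lesssim1,\qquad L\|x''\|^2\le\delta^2 .
\]
Thin vectors can be added, with both parameters adding. Applying a simple matrix $S$ on $H$ with $\|S\|\le b\lesssim1$ multiplies $\delta$ by $b$.

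Let $\Phi\in E$ and $\chi\in H\ot H'$ be simple unit vectors, and put $\tau=\Tr_{H'}\chi\chi^*$. Assume $\tau\preceq I/m$ with $m\ge1$. Assume also $W\chi=\chi$ for a simple $W$ with $0\preceq W\preceq I$ and $\Tr W^2\lesssim m$. For $s=1,2$, let $Q_s$ be a constant Hermitian contraction on $H\ot E$, and put
\[
A_s=\la Q_s\ra_\Phi,\qquad\Delta_s=(I\ot\Phi^*)Q_s .
\]
Let $q=1+\log\dim E$. Put $\kappa=1$ if $\chi=\Phi$ (with $H'=\C$ and $E=H$), and $\kappa=q$ otherwise.

\begin{theorem}\label{resp}
For all small $\beta,\eps>0$ there are $c,C>0$ with the following property. Suppose $\|A_s\chi\|\le\theta^2$ for $s=1,2$, where $1\lesssim\theta\le1/\kappa$. Then one of the following holds.
\begin{itemize}
\item[(a)] We may assume $\Tr(\tau\Pi_R)\ge1-\eps$, where $\Pi_R$ projects onto a constant subspace $R$ of dimension at most $mn^\beta$.
\item[(b)] There are vectors $u\in H\ot H'\ot\mathcal F$ and $y\in\Phi^\perp\ot\mathcal F$ with $L\|u\|^2\le C$ and $L\|y\|^2\le C\kappa$, such that $A_su+\Delta_s(\chi\ot y)$ is $(m,C\theta\kappa)$-thin for $s=1,2$, while $u$ is not $(mn^c,c)$-thin.
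\end{itemize}
\end{theorem}

\begin{proof}
Put $\eta=\beta\eps/100$, $\ell=\lceil\theta^{-4}\rceil$ and $N_0=\lfloor n^{\eta/2}\rfloor$. Consider the state
\[
\rho=L\big(\tau^{\ot N_0}\ot(\Phi\Phi^*)^{\ot\ell}\big).
\]
We mix in a fraction $n^{-N_0}$ of the maximally mixed state. This has no effect on the estimates and bounds the logarithms of all marginals by $O(N_0\log n)$. Call the factors $H$ \emph{sites} and the factors $E$ \emph{copies}.

\smallskip\noindent\emph{Step 1: choice of scale.}
In the marginal on $j$ sites and all copies, let $a(j)$ be the conditional entropy of one site given the rest. Let $b(j)$ be that of one copy. Both are nonincreasing, $|a|\le\log n$, $|b|\le q$, and $a=b$ if $\chi=\Phi$. The iteration $N\mapsto N+\lceil\theta^2N\rceil$ takes $\Omega(\theta^{-2}\log n)$ steps to go from $n^{\eta/4}$ to $N_0$. So for some $N\ge n^{\eta/4}$ and $k=\lceil\theta^2N\rceil$,
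\begin{equation}\label{cmi}
a(N)-a(N+k)=O(\theta^2),\qquad b(N)-b(N+k)=O(\kappa\theta^2).
\end{equation}

\smallskip\noindent\emph{Step 2: small conditional entropy gives (a).}
Suppose $a(N+k)\le\log m+2\eta\log n$. Lemma~\ref{code} gives a code $X$ for the last site with $-\Tr\rho\log X\le\log m+3\eta\log n$. Also $\Tr\rho X\le1/m$, because $\tau\preceq I/m$. Hence the positive part of $-\log X-\log m$ has mean at most $3\eta\log n+1$.

By Markov's inequality, the spectral projector $Q$ of $X$ for eigenvalues at least $n^{-\beta/2}/m$ has probability at least $1-\eps/10$. Moreover $\Tr_HQ\preceq mn^{\beta/2}I$.

Let $K$ be the partial expectation of $Q$ over the other sites and the copies. Apply Lemma~\ref{pin} with mean square error $\eps^2m/100$. Since $\Tr\tau^2\le1/m$, some $L'$ has $L'\Tr(\tau L'(K))\ge1-\eps/5$. Let $R$ be the span of the eigenvectors of $L'(K)$ with eigenvalue at least $1/2$. Then (R2) gives (a).

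From now on let $\mathsf C$ consist of the first $N$ sites and the copies, and let $\mathsf A$ consist of the next $k$ sites. In the remaining case,
\begin{equation}\label{large}
S(\mathsf A|\mathsf C)\ge k\,a(N+k)\ge k(\log m+2\eta\log n).
\end{equation}

\smallskip\noindent\emph{Step 3: construction of $u$ and $y$.}
Let $V$ be the isometry of Lemma~\ref{petz} that creates $\mathsf A$ from $\mathsf C$. The two differences in \eqref{cmi} are the conditional mutual informations of $\mathsf A$ with one site and with one copy. Choose $z$ so that both errors in the lemma are within a constant factor of these bounds.

Put $\xi=\chi^{\ot N}\ot\Phi^{\ot\ell}$ and $w=V\xi$. For $i\le N$, let $P_i$ be the projector $\chi\chi^*$ on site $i$ and its factor $H'$. For the $k$ new sites put $P_i=0$, and attach a dummy factor $H'$. Let $w_i=(I-P_i)w$ and $\hat\nu=\frac1\ell\sum_j(I-\Phi\Phi^*)_j$. Since $V'_z$ leaves the chosen site or copy untouched,
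\begin{equation}\label{few}
\sum_{i\le N+k}L\|w_i\|^2\le C_1k,\qquad L\la w,\hat\nu w\ra=O(\kappa\theta^2).
\end{equation}
The spectral projectors of $\hat\nu$ are polynomials in $\Phi\Phi^*$. Let $\Pi$ project onto $\hat\nu\le\nu$, where $\nu=O(\kappa\theta^2)$ is large enough that $\nu\ge1/\ell$ and $L\|\Pi w\|^2\ge1-\eta/20$.

Fix $s$ and drop it from the notation. Let $\bar Q_i$ be the average of $Q$ over the pairs formed by site $i$ and one copy. As $V$ maps $\rho_{\mathsf C}$ to $\rho_{\mathsf{AC}}$, we have $L\|\bar Q_iw\|^2=L\|\bar Q_1\xi\|^2\le4\theta^4$ for every site $i$.

For an orthonormal basis $(e_a)$ of $E$, put $\Delta_a=\Delta(I\ot e_a)$ and $c_a=\frac1\ell\sum_j(\Phi e_a^*(I-\Phi\Phi^*))_j$. Then
\[
\bar Q_i=A_i+\Lambda_i+\Lambda_i^*+R_i,\qquad\Lambda_i=\sum_a(\Delta_a)_i\ot c_a .
\]
Here $R_i$ commutes with $\hat\nu$ and $\|\Pi R_i\|\le2\nu$. The operator $\Lambda_i$ lowers $\hat\nu$ by $1/\ell$. Convexity gives $\Lambda_i^*\Lambda_i\preceq\hat\nu$ and $\sum_ac_a^*c_a\preceq\hat\nu$.

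Write $\Pi\Lambda_iP_iw=\Lambda_i(\chi\ot\zeta_i)$ and $\Pi\Lambda_i^*P_iw=\Lambda_i^*(\chi\ot\zeta_i')$. The vectors $\zeta_i,\zeta_i'$ have norm at most one, are supported on $\hat\nu\le2\nu$, and do not depend on $s$. Regard site $i$ as the distinguished factor $H$ of the $i$-th summand, and define
\[
u=\frac1{\sqrt k}\bigoplus_i\Pi w_i,\qquad
y=\frac1{\sqrt k}\bigoplus_i\sum_ae_a\ot c_a\zeta_i,\qquad
\phi=\frac1{\sqrt k}\bigoplus_i\sum_ae_a\ot c_a^*\zeta'_i .
\]
Then $L\|u\|^2\le C_1$ and $L\|y\|^2=O(\kappa)$.

Expand $\Pi\bar Q_iw$ using $w=P_iw+w_i$. The terms $A_iP_iw$ and $\Pi R_iw$ have norm $O(\nu)$, and $\Pi(\Lambda_i+\Lambda_i^*)w_i$ has norm $O(\sqrt\nu\|w_i\|)$. Summing squares over $i$ gives
\begin{equation}\label{lin}
L\|Au+\Delta(\chi\ot y)+\Delta^\sharp(\chi\ot\phi)\|^2=O(\theta^2\kappa^2),
\end{equation}
where $\Delta^\sharp(x\ot e_a)=\Delta_a^*x$.

It remains to see that the last term in \eqref{lin} is thin. Commuting $c_a$ past $c_b^*$ shows that, for $0\preceq Z\preceq bI$,
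\[
\la\phi,Z\phi\ra\le O(\kappa)\,b+\theta^2\Tr Z .
\]
The matrix $B^\sharp=\Tr_H(\tau\Delta^{\sharp*}\Delta^\sharp)$ has trace at most one. Let $F$ be a step of $B^\sharp$ at $[\theta^2,2\theta^2]$, so that $\Tr F\lesssim1$. Then $\|\Delta^\sharp(\chi\ot(I-F^2)\phi)\|^2=O(\theta^2\kappa)$. The remaining part is $\Delta^\sharp(W\ot F)(\chi\ot F\phi)$, where $\|F\phi\|^2\lesssim1$. The matrix $\Delta^\sharp(W\ot F)$ has operator norm at most $\|F\|_2$ and Frobenius norm at most $\|W\|_2\|F\|_2$. This proves the thinness claim in (b).

\smallskip\noindent\emph{Step 4: $u$ is not thin.}
Let $\mathsf P_b$ and $\mathsf P'_{b}$ be the spectral projectors of $\rho_{\mathsf{AC}}$ and $\rho_{\mathsf C}$ for the interval $(e^{-b-1},e^{-b}]$. There are $n^{O(1)}$ of them. Put $V_{bb'}=\mathsf P_bV\mathsf P'_{b'}$. From $\mathsf P'_{b'}\preceq e^{b'+1}\rho_{\mathsf C}$ we get $\Tr_{\bar{\mathsf A}}V_{bb'}V_{bb'}^*\preceq e^{b'-b+1}I$.

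The matrices $V_{bb'}\rho_{\mathsf C}^{1/2}$ are mutually orthogonal. Their squared norms $\|\mathsf P_b\rho_{\mathsf{AC}}^z\mathsf P'_{b'}\|_2^2$ form a probability distribution. Under it, $b-b'$ has mean $S(\mathsf A|\mathsf C)\pm1$, and each pair has probability at most $n^ke^{b'-b+1}$. By \eqref{large}, the event $b-b'\ge k(\log m+\eta\log n)$ has probability at least $\eta/2$. Let $V_0$ be the sum of the $V_{bb'}$ over this event. Then
\begin{equation}\label{V0}
L\|(V-V_0)\xi\|^2\le1-\eta/2,\qquad
\Tr_{\bar{\mathsf A}}V_0V_0^*\preceq n^{O(1)}m^{-k}n^{-\eta k}I .
\end{equation}

Suppose $u$ is $(mn^c,c)$-thin, with matrix $X$. A step of $XX^*$ at a sufficiently low level $\gtrsim1$ gives $0\preceq W'\preceq I$ with $\Tr W'\le mn^{2c}$ and $L\la u,(I-W')u\ra\le3c^2$. On each site consider the measurement with outcomes $0,1,2$ given by
\[
P_i,\qquad(I-P_i)W'(I-P_i),\qquad(I-P_i)(I-W')(I-P_i).
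\]
Let $T$ be $\Pi$ times the event that at most $j=20C_1k/\eta$ outcomes are nonzero and at most $60c^2k/\eta$ equal $2$. By \eqref{few} and Markov's inequality, $L\la w,Tw\ra\ge1-3\eta/20$.

The operator for outcome $1$ is at most $2W'+2P_i$. So $T$ is bounded by a sum of $n^{o(k)}$ products of the following form. There is a set $\mathcal S$ of at most $j$ sites, containing the new ones. The product has the factor $P_i$ outside $\mathcal S$, and a factor $W'$ or $I$ on each site of $\mathcal S$. At most $60c^2k/\eta$ of these factors are $I$.

Compressing $V_0$ by $\chi$ on the sites outside $\mathcal S$ preserves the second bound in \eqref{V0}. The input on the old sites of $\mathcal S$ is at most $m^{-(|\mathcal S|-k)}I$, and the copies have total dimension at most $e^{\ell q}=n^{o(k)}$. Therefore
\[
L\la V_0\xi,TV_0\xi\ra\le n^{-\eta k+2cj+60c^2k/\eta+o(k)} .
\]
For $c$ small in terms of $\eta$ and $C_1$, this tends to zero. Then \eqref{V0} gives $L\la w,Tw\ra\le1-\eta/2+o(1)$, a contradiction.
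\end{proof}

\section{Removing the advice from a test}\label{advice}

\begin{theorem}\label{remove}
For all small $\beta,p>0$ there is $p'>0$ with the following property. Let $v\in H$ and $\Phi$ be simple unit vectors. Let $Q$ be constant with $0\preceq Q\preceq I$, $\Tr_HQ\preceq rI$ and $\la Q\ra_{v\ot\Phi}\ge p$. Then we may assume $\|\Pi v\|^2\ge p'$ for a constant projector $\Pi$ of rank at most $rn^{6\beta}$. The same holds with $H$ replaced by a constant subspace.
\end{theorem}

\begin{proof}
We maintain a constant code $X_0$, with simple advice, and a constraint $\la-\log X_0\ra\le h$. The expectation is taken in $v$ and the advice. Start with $X_0=I/n$ and $h=\log n$. Since $-\log X_0\succeq I-X_0$ and $\la X_0\ra\le1$, we always have $h\ge0$. It suffices to show that either the conclusion holds or $h$ can be decreased by $\frac{p\beta}{10}\log n$.

Put $X=(X_0+Q/r+I/n)/3$, and let $\Phi\in E$ now denote the combined advice. Then $X$ is a code with $\la-\log X\ra\le h+2$. Let $\Lambda$ be its spectral projector for eigenvalues at least $n^{-\beta}/r$. From $Q\preceq3rX$ we get $Q\preceq2\Lambda+6n^{-\beta}I$. Hence $\la\Lambda\ra_{v\ot\Phi}\ge p/3$.

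Let $K=\la X^{1/2}\Lambda\ra_\Phi$. Then $\|K\|_2\le1$ and $\Tr K\le(rn^\beta)^{1/2}$. By Lemma~\ref{pin} we may choose $L$ so that $\hat K=L(K)$ satisfies $L\|K-\hat K\|_2^2\le n^{-2\beta}$. Let $\Pi$ be the spectral projector of $\hat K$ for eigenvalues at least $n^{-3\beta}r^{-1/2}$. It has rank at most $rn^{6\beta}$, and $\|\Pi^\perp\hat K\|_2\le n^{-\beta}$. If $L\|\Pi v\|^2\ge2p'$, we finish by (R2).

Otherwise put
\[
Z_0=X^{1/2}(I-\Lambda+n^\beta\Lambda),\qquad Z=\Pi^\perp Z_0\Pi^\perp+n^{-1/2}\Pi,\qquad s=\|\la Z\ra_\Phi\|_2^2 .
\]
Then $0\le s\le O(n^{2\beta})$ and $L(s)=O(1)$. The operator Jensen inequality gives $\log Z\succeq\Pi^\perp(\log Z_0)\Pi^\perp-\frac12\Pi\log n$. So, for small $p'$,
\begin{equation}\label{Z}
L\la-\log Z\ra_{v\ot\Phi}\le\frac h2-\frac{p\beta}4\log n .
\end{equation}

Let $k=\lceil1+\log\dim E\rceil$, and consider the state $L((vv^*\ot\Phi\Phi^*)^{\ot k})$. Let $\rho_k$ be its marginal on $H^{\ot k}$. Strong subadditivity gives $S(\rho_k)\le kS(H|E)+2\log\dim E\le k(h+4)$.

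Round the eigenvalues of $\rho_k+n^{-k}I$ up to powers of $e$ to get $Y_0$, and let $\mathcal P$ be the corresponding pinching. Put $Y=Y_0^{1/2}\mathcal P(Z^{\ot k})$ and $O=\Tr_{H^{\ot k}}Y$. Then
\[
-\log Y\preceq-\tfrac12\log Y_0-\sum_i\log Z_i+O(\log(k\log n)),\qquad
\la O\ra_{\Phi^{\ot k}}=\Tr\big(Y_0^{1/2}\la Z\ra_\Phi^{\ot k}\big)\le3(1+s)^k .
\]
Choose a polynomial $\varphi$ of degree $\lesssim n^{2\beta}$ with $1\le\varphi(s)(1+s)^k\le2$ on the range of $s$. The inequality $\log x\le ks+x\varphi(s)$ holds on that range for every $x>0$. Applying it to the eigenvalues of the constant matrix $O$ gives $\la\log O\ra_{\Phi^{\ot k}}\le ks+6$.

Now \eqref{dp} and \eqref{Z} yield
\[
S(H^{\ot k}|E^{\ot k})\le k\Big(h-\frac{p\beta}5\log n\Big).
\]
By the chain rule, some copy of $H$ has conditional entropy at most $h-\frac{p\beta}5\log n$, given the preceding ones and $E^{\ot k}$. Apply Lemma~\ref{code} to this marginal, slightly regularized, and average the resulting code with $I/n$. Its logarithm has norm $O(\log n)$ and its advice is simple. Rule (R2) gives the required new constraint.
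\end{proof}

\section{Large filters contain compressible vectors}\label{compress}

The aim of this section is the following result.

\begin{theorem}\label{comp}
For every $\mu>0$ there is $c_1>0$ with the following property. Let $(K,W)$ be a filter on $H$ of size $m\ge n^\mu$. Let $\sigma\succeq I/n$ be constant with $\Tr\sigma=O(1)$, and fix $\eps>0$. Then we may assume that a simple unit vector $v$ and a constant projector $\Pi$ satisfy
\[
\|(I-W)v\|\le\eps,\qquad\|\Pi v\|^2\ge c_1,\qquad\Tr\sigma\Pi\le n^{-c_1}.
\]
\end{theorem}

The difficulty is that the range of $K$ depends on the variables, so a fixed subspace need not meet it. We first exhibit this range as a tensor factor of a constant space.

\subsection{Filling a constant subspace}

\begin{lemma}\label{fill}
Let $(K,W)$ be a filter on $H$ of size $m\ge n^\mu$, and let $\eta>0$ be small. We may assume there are a constant subspace $R\subseteq H$, a filter $(K',W')$ of size $g$ on a space $F$, and an encoded contraction $\Gamma:H\ot F\to R$ such that
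\begin{equation}\label{inv}
\Tr\Gamma(K^2\ot K'^2)\Gamma^*\gtrsim mg
\end{equation}
and $\dim R\lesssim n^\eta mg$.
\end{lemma}

\begin{proof}
Start with $R=H$, $F=\C$ and $\Gamma=I$. We show that either we can finish, or we can keep \eqref{inv} and multiply $g$ by a fixed power of $n$. The trace in \eqref{inv} is at most $n$, so the second case occurs a bounded number of times.

Put $X=\Gamma(K\ot K')$ and $A=XX^*$. Then $mg\lesssim\Tr A=O(mg)$. With $Y=W^2\ot W'^2$ and any constant $s>0$,
\[
\Tr A^2\ge2s\Tr(XYX^*)-s^2\Tr Y^2\ge2s\Tr A-O(s^2mg).
\]
So $\Tr A^2\gtrsim mg$. Hence a step of $A$ at $[\gamma/2,\gamma]$ has trace $\gtrsim mg$, for some $\gamma\gtrsim1$. Let $W_0$ be a step of $A$ at $[\gamma/8,\gamma/4]$. It satisfies $\Tr W_0^2\lesssim mg$.

Let $\theta\gtrsim1$ be small, to be fixed below. Cover $[\gamma/2,1]$ by bumps of width at most $\theta^2$. By binary search we may assume $\Tr b(A)^2\ge m'$ for one such bump $b$, centred at $\lambda\ge\gamma/2$, where $mg\lesssim m'\lesssim mg$. Let $\chi$ be $b(A)$, normalized as a vector in $H\ot H$. Then
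\[
\tau\preceq I/m',\qquad\tau\preceq3A/(\gamma m'),\qquad W_0\chi=\chi,\qquad\|(A-\lambda)\chi\|\le\theta^2 .
\]

We will apply Theorem~\ref{resp} with $\beta=\eta$ and a fixed small $\eps$. For $Q_1=Q_2$ take a Hermitian encoding of $A-\lambda$, scaled to a contraction. The matrix $B=\Tr_H(\tau\Delta^*\Delta)$ is encoded, since $\chi$ may serve as advice. Let $f$ be a step at $[\theta^2,2\theta^2]$, and use (R1) to compare $\Tr f(B)$ with $n^{c/2}$.

Suppose $\Tr f(B)\le n^{c/2}$. If alternative (b) held, we could write
\[
\Delta(\chi\ot y)=\Delta(W_0\ot f(B))(\chi\ot y)+\Delta(\chi\ot(I-f(B))y).
\]
The last term has squared norm at most $2\theta^2\|y\|^2$. So $A_1u$ would be $(m'n^{c/2},O(\theta\kappa))$-thin. We have $u=W_0u+SA_1u$ for a polynomial $S$ in $A$, with $\|S\|\lesssim1$ independently of $\theta$. For small $\theta$ this makes $u$ $(m'n^c,c)$-thin, contrary to (b). Thus (a) holds and $\Tr(\Pi_RA)\gtrsim mg$. Replacing $\Gamma$ by $\Pi_R\Gamma$ finishes the proof.

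Suppose instead $\Tr f(B)\ge n^{c/2}$. Lemma~\ref{filter} gives a filter $(K'',W'')$ of size $g'\ge n^{c/2}/2$ with $\Tr(BK''^2)\gtrsim g'$. Replace $\Gamma$ by $\Delta(\Gamma\ot I)$, and replace $(K',W')$ by its tensor product with the new filter. Then \eqref{inv} persists, because
\[
\Tr\Delta(A\ot K''^2)\Delta^*\ge\tfrac13\gamma m'\Tr(BK''^2)\gtrsim mgg' . \qedhere
\]
\end{proof}

\subsection{A random observable on the filter}

\begin{lemma}\label{test}
Under the hypotheses of Theorem~\ref{comp}, there is $\eta>0$, depending only on $\alpha$ and $\mu$, such that we may assume
\[
\|(I-W)v\|\le\eps,\qquad\la Q\ra_{v\ot\Phi}\ge\tfrac12,\qquad\Tr_H(\sigma Q)\preceq n^{-\eta}I ,
\]
for simple unit vectors $v,\Phi$ and a constant $0\preceq Q\preceq I$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{fill}. Put $r=\dim R$ and $\Gamma_1=\Gamma(K\ot I)$.

\smallskip\noindent\emph{Step 1: the observable.}
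For a Gaussian matrix $G$ on $R$, define
\[
z_0=r^{-1/2}\Tr_F(\Gamma^*G\Gamma),\qquad z=Kz_0K=\sum_j\gamma_jZ_j ,
\]
where the $\gamma_j$ are independent standard Gaussians. For Hermitian $X$ on $H$, Wick's formula gives
\begin{equation}\label{cov}
\sum_j\Tr(XZ_jXZ_j)=\frac1r\|\Tr_H(X\Gamma_1^*\Gamma_1)\|_2^2,\qquad
\sum_j(\Tr XZ_j)^2=\frac1r\|\Gamma_1X\Gamma_1^*\|_2^2\le\|X\|^2 .
\end{equation}

Let $\Sigma$ swap two copies of $H$. The matrix $Y=(I\ot\Gamma)\Sigma(I\ot\Gamma^*)$ on $H\ot R$ is encoded, and $z_0=r^{-1/2}\Tr_R(YG)$. Apply \eqref{tropp} to a Hermitian encoding of $Y$. It gives $b\lesssim1$ such that, for every $x\ge1$, both $z_0$ and $z$ have Hermitian encodings of norm at most $xb$, except with probability $e^{-x^2}$.

\smallskip\noindent\emph{Step 2: its spectrum is spread out.}
Put $w=n^{-5\eta}$, and let $x_a$ range over the points of $2w\mathbb Z$ with $|x_a|\le2b+w$. On $[-w^{-2},w^{-2}]$ choose bumps $h_a$ of degree $\lesssim w^{-3}$, equal to $1$ within distance $w$ of $x_a$ and to $0$ beyond distance $2w$. The encodings have norm above $w^{-2}$ with probability at most $\exp(-w^{-4}/b^2)$. For polynomials of these degrees, that event contributes negligibly to Gaussian expectations. Define
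\[
U_a=h_a(z)^2,\qquad\Theta_a=\Gamma_1(U_a\ot K'^2)\Gamma_1^*,\qquad\beta_a=\frac{\Tr\Theta_a}{mg}.
\]
Then $\sum_aU_a\preceq3I$ and $\sum_a\beta_a=O(1)$.

Fix $a$. Choose a polynomial $h$ of degree $\lesssim w^{-3}$, with $h^2\ge1$ within distance $4w$ of $x_a$ and with $\int h^2=O(w)$ over $[-w^{-2},w^{-2}]$. Let $f$ be the primitive of $h^2$ with $f(0)=0$. Write $z_l,z_r$ for left and right multiplication by $z$. Gaussian integration by parts gives
\[
\E\Tr(zf(z))=\E\sum_j\Big\la Z_j,\int_0^1h(sz_l+(1-s)z_r)^2\,ds\;Z_j\Big\ra .
\]
The left side is $\lesssim wm$, because $z=Kz_0K$.

Let $U=h_a(z_l)^2h_a(z_r)^2$. We have $0\preceq U\preceq I$, so multiplying the integrand by $U$ decreases it. Next use
\[
h(x)^2\ge1-\frac{(x-x_a)^2}{16w^2},\qquad h_a(x)^2(x-x_a)^2\le4w^2h_a(x)^2,
\]
together with convexity of the square. These show that the integral is at least $U/2$.

The first identity in \eqref{cov}, with Cauchy--Schwarz against $K'^2$, now gives $\E(\Tr\Theta_a)^2\lesssim wmrg$. Thus $\E\beta_a^2\lesssim n^{-4\eta}$, and so $\E\beta_a\lesssim n^{-2\eta}$.

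The Gaussian Poincar\'e inequality is derivable for polynomials, by Hermite expansion. With the second bound in \eqref{cov} it gives $\operatorname{Var}\beta_a\le n^{O(\eta)}/m^2$. For $\eta$ small compared with $\mu$, we conclude that $\sum_a\E\beta_a^2\lesssim n^{-2\eta}$. Fix $G$ so that the encodings have norm at most $2b$ and
\begin{equation}\label{spread}
L\Big(\sum_a\beta_a^2\Big)\lesssim n^{-2\eta}.
\end{equation}

\smallskip\noindent\emph{Step 3: constant operators for the spectral windows.}
Average the encoding of $z$ over $n^{O(\eta)}$ copies of its advice to get $\bar z$. By \eqref{avg} we can ensure $\|\la h_a(\bar z)^2\ra-U_a\|\le n^{-\eta}$. Let $\tilde\Gamma_1$ encode $\Gamma_1$ with separate advice, and put $Q_a=\tilde\Gamma_1h_a(\bar z)^2\tilde\Gamma_1^*$. These matrices are positive semidefinite, their sum has norm $\lesssim1$, and
\[
P_a:=\la Q_a\ra\succeq\Theta_a-n^{-\eta}I .
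\]
Apply Lemma~\ref{pin} to $\bigoplus_aQ_a$. We can choose $L$ so that \eqref{spread} still holds and the constant matrices $\hat P_a=L(P_a)$ satisfy
\[
L\sum_a\|P_a-\hat P_a\|_2^2\lesssim rn^{-2\eta}\lesssim n^{-\eta}mg .
\]

We claim that, for any polynomial weights $0\le\omega_a\le1$ with $\sum_a(1-\omega_a)\lesssim n^\eta$,
\begin{equation}\label{corr}
L\sum_a\omega_a\Tr(\Theta_a\hat P_a)\gtrsim mg ,
\end{equation}
where the implied factor does not depend on the weights.

Since $\sum_a\Tr\Theta_a^2=O(mg)$, it suffices to prove this with $\Theta_a$ in place of $\hat P_a$. Put $X_a=\Gamma_1(h_a(z)\ot K')$ and $Y_a=WU_aW\ot W'^2$. Then $\sum_a\Tr Y_a^2=O(mg)$, and for any constant $s>0$,
\[
\Tr\Theta_a^2\ge2s\,mg\,\beta_a'-s^2\Tr Y_a^2,\qquad
mg\,\beta_a'=\Tr(X_aY_aX_a^*)=\Tr\Gamma_1(U_a^2\ot K'^2)\Gamma_1^* .
\]
We have $0\le\beta_a'\le\beta_a$. Also $\sum_a\beta_a'\gtrsim1$, by \eqref{inv} and $\sum_aU_a^2\succeq I/2$. Finally, Cauchy--Schwarz and \eqref{spread} give $L\sum_a(1-\omega_a)\beta_a\lesssim n^{-\eta/2}$. A small $s\gtrsim1$ proves the claim.

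\smallskip\noindent\emph{Step 4: the test.}
Let $\chi'\in F\ot F$ be the normalization of $K'$. Put
\[
\Gamma_2=(\Gamma_1\ot I)(I\ot\chi'),\qquad C_a=\Gamma_2^*\hat P_a\Gamma_2 .
\]
Then $\Tr(U_aC_a)=\Tr(\Theta_a\hat P_a)/\Tr K'^2$ and $WC_a=C_a$.

Let $\bar\Gamma_2$ be an averaged encoding of $\Gamma_2$, with advice $\Phi$, and put $\tilde C_a=\bar\Gamma_2^*\hat P_a\bar\Gamma_2$. The sums of the $C_a$ and of the $\tilde C_a$ are at most $c_0I$, with $c_0\lesssim1$. Let $f$ be a step at $[s/2,s]$, where $s\gtrsim1$ is small. By \eqref{avg} for $\Gamma_2$ and its adjoint, we can make $\la f(\tilde C_a)\ra_\Phi$ as close as we like to $f(C_a)$.

We have $\sum_af(\tilde C_a)\preceq(2c_0/s)I$. Let $E_a$ be the spectral projector of $\Tr_H(\sigma f(\tilde C_a))$ for eigenvalues at most $n^{-\eta}$. Then $\pi_a=\|E_a\Phi\|^2$ satisfies $\sum_a(1-\pi_a)\lesssim n^\eta$.

Take $p$ as in (R4), for a small constant $\eps'$, and apply \eqref{corr} with $\omega_a=\pi_a^{2p}$. The inequality $x\le s+2c_0f(x)^{2p}$ on $[0,c_0]$ gives
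\[
m\lesssim L\sum_a\omega_a\Tr(WU_aWC_a)\le O(sm)+2c_0\sum_aL\Tr(\pi_af(C_a))^{2p}.
\]
For small $s$, some $a$ therefore has $L\Tr(\pi_af(C_a))^{2p}\ge1/n$. Rule (R4) gives a unit vector $v$ with $\pi_a\,v^*f(C_a)v\ge1-2\eps'$. Since $Wf(C_a)=f(C_a)$, the vector $v$ and the matrix $Q=E_af(\tilde C_a)E_a$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comp}]
Apply Lemma~\ref{test}. Split the spectrum of $\sigma$ into $j\le5/\eta$ bands of the form $[n^{-a},n^{-a+\eta/4})$, with spectral projectors $B_1,\dots,B_j$. Since $Q\preceq j\sum_iB_iQB_i$, we may assume $\la BQB\ra_{v\ot\Phi}\ge1/2j^2$ for one band $B$. For this band, $\Tr_H(BQB)\preceq n^{a-\eta}I$.

Apply Theorem~\ref{remove} in the range of $B$, to the normalization of $Bv$, with $6\beta=\eta/2$. We obtain $\Pi\preceq B$ of rank at most $n^{a-\eta/2}$, with $\|\Pi v\|^2$ bounded below by a constant depending only on $\eta$. Then $\Tr\sigma\Pi\le n^{-\eta/4}$.
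\end{proof}

\section{Convergence of the DPS hierarchy}\label{proof}

\subsection{Rounding a consistent system}

For a Hermitian $M$ on $H\ot H$, write $M(\psi)=\la M\ra_{\psi\ot\psi}$.

\begin{theorem}\label{round}
Fix a small $\eps>0$. Let $M$ be a constant Hermitian contraction on $H\ot H$ that commutes with the swap $\Sigma$. Suppose that, in a consistent system, a simple unit vector $\psi$ satisfies $M(\psi)\ge m_0$. Then some constant unit vector $x$ has $M(x)\ge m_0-O(\sqrt\eps)$, with an absolute implied constant.
\end{theorem}

\begin{proof}
Choose $\beta$ small compared with $\alpha$. Let $c$ be given by Theorem~\ref{resp}, and let $c_1$ be given by Theorem~\ref{comp} for $\mu=c/3$. Then choose small constants $s$, $\delta$ and $\theta$, in this order.

We maintain a constant Hermitian $\lambda\preceq I$ with $\Tr n^{-\lambda}=O(1)$, starting from $\lambda=I$. In particular $\lambda\succeq-o(1)I$. The objective is
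\[
h=M-\frac\eps2(\lambda\ot I+I\ot\lambda).
\]
Initially $h(\psi)\ge m_0-\eps$, and always $h(\psi)\le1+o(1)$. Each round either finishes the proof or increases $h(\psi)$ by a fixed constant. So there are boundedly many rounds.

Put $h_\psi=\la h\ra_\psi$, $h'=\la h\Sigma\ra_\psi$ and $P=I-\psi\psi^*$. We may assume $|h(\psi)-e|\le\theta^2/2$ for a constant $e$.

\smallskip\noindent\emph{Large gradient.}
Let $v=(h_\psi-h(\psi))\psi$. If $\|v\|^2\ge\theta^4/4$, normalize $\psi+s'v$ for a small absolute constant $s'$. This gains $\Omega(\theta^4)$ and ends the round. So we may assume $\|(e-h_\psi)\psi\|\le\theta^2$.

The Hessian $D=P(e-h_\psi-h')P+\psi\psi^*$ is encoded and Hermitian. Let $f$ be a step at $[-2\delta^2,-\delta^2]$, and use (R1) to compare $\Tr f(-D^2)$ with $n^{c/2}$.

\smallskip\noindent\emph{Few flat directions.}
Suppose $\Tr f(-D^2)\le n^{c/2}$. Apply Theorem~\ref{resp} with $\chi=\Phi=\psi$, $m=1$, $W=\psi\psi^*$, $Q_1=(I-\Sigma)/2$ and $Q_2=(e-h)/4$. If (b) held, the vectors
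\[
r_1=Pu-y,\qquad r_2=(e-h_\psi)u-h'y
\]
would be $(1,O(\theta))$-thin. The difference between $Du$ and $Pr_2-Ph'r_1$ factors through $\psi\psi^*$, so $Du$ would be $(1,O(\theta))$-thin too. Now $u=f(-D^2)u+SDu$ for a polynomial $S$ in $D$ with $\|S\|=O(1/\delta)$. For small $\theta$ this makes $u$ $(n^c,c)$-thin, a contradiction.

So (a) holds, and $\|\Pi_R\psi\|^2\ge1-\eps$ with $\dim R\le n^\beta$. Let $\psi'$ be the normalization of $\Pi_R\psi$. We have $M(\psi)\ge h(\psi)-o(1)$, and hence $M(\psi')\ge m_0-O(\sqrt\eps)$.

For $k=\lceil n^{2\beta}\rceil$, the matrix $L((\psi'\psi'^*)^{\ot k})$ is a state on $S^k(R)$. By the de Finetti theorem \cite{CKMR}, its marginal on two registers is within trace distance $O(\dim R/k)=o(1)$ of a mixture of states $xx^*\ot xx^*$. One of these constant vectors $x$ proves the theorem.

\smallskip\noindent\emph{Many flat directions.}
Suppose $\Tr f(-D^2)\ge n^{c/2}$. Lemma~\ref{filter} gives a filter of size at least $n^{c/3}$ with $\|DW\|=O(\delta)$. Theorem~\ref{comp}, applied with $\sigma=n^{-\lambda}$, gives a unit vector $v$ and a constant projector $\Pi$ with
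\[
\|Dv\|=O(\delta),\qquad\|\Pi v\|^2\ge c_1,\qquad\Tr\sigma\Pi\le n^{-c_1}.
\]
In particular $|\psi^*v|=O(\delta)$. Put $\lambda'=\lambda-c_1\Pi$. The Golden--Thompson inequality gives
\[
\Tr n^{-\lambda'}\le\Tr(\sigma n^{c_1\Pi})\le\Tr\sigma+1 .
\]

Let $\psi_j$ be the normalization of $\psi+\mathbf i^jsPv$, for $j=0,1,2,3$. Averaging over $j$ removes all terms of nonzero phase, and we find
\[
\frac14\sum_jh(\psi_j)\ge h(\psi)-2s^2v^*Dv-O((\delta+\theta^2)s^2+s^4),\qquad
\frac14\sum_j\|\Pi\psi_j\|^2\ge\frac{c_1s^2}3 .
\]
So the objective built from $\lambda'$ has average at least
\[
h(\psi)+\frac{\eps c_1^2s^2}3-O((\delta+\theta^2)s^2+s^4)
\]
over the four vectors. For our choice of $s,\delta,\theta$ this exceeds $h(\psi)$ by a constant. By (R1) we may assume the gain for one of the $\psi_j$. Replacing $(\psi,\lambda)$ by $(\psi_j,\lambda')$ ends the round.
\end{proof}

\subsection{Proof of the main results}

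We use the moment description of the hierarchy from \cite[Section 5]{GLS}, also recalled in \cite{BL}. If $\rho\in\DPS^{(t)}_n$, there is a Hermitian linear functional $\Lambda$ on polynomials of degree at most $2$ in $(x,\bar x)$ and at most $2t$ in $(y,\bar y)$. It is nonnegative on the polynomials $p\bar p$, vanishes on the multiples of $1-\|y\|^2$, and satisfies $\Lambda(xx^*\ot yy^*)=\rho$.

\begin{proof}[Proof of Theorem~\ref{main}]
For $0\preceq M\preceq I$, let $m^*$ be the maximum of $\la M\ra_{x\ot y}$ over constant unit vectors $x,y$. By the minimax theorem it suffices to show that $s=\Tr M\rho$ is at most $m^*+O(\sqrt\eps)$, for every fixed small $\eps$. We may suppose $s>\eps$.

The functional $L(f)=\Lambda(\|x\|^2f)$ is a pseudo-expectation for the system $\|y\|^2=1$, since $t\ge n^\alpha$. Put $F=\la M\ra_y$, so that $0\preceq F\preceq I$. If $X\succeq0$ is derivable in $y$, then $\Lambda(x^*Xx)\ge0$. Therefore
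\[
L(\Tr F^{2p})\ge\Lambda(x^*F^{2p}x)\ge s^{2p}+2ps^{2p-1}\big(\Lambda(x^*Fx)-s\big)=s^{2p}.
\]
By (R4) we may assume $\la M\ra_{v\ot y}\ge s-2\eps$ for a simple unit vector $v$.

Put $\psi=(v\oplus y)/\sqrt2\in\C^{2n}$. Let $M'$ act on $\C^{2n}\ot\C^{2n}$ as $M/2$ and $\Sigma M\Sigma/2$ on the two mixed blocks, and as zero on the other two. Then $M'(\psi)\ge(s-2\eps)/4$. On constant unit vectors, $M'$ has maximum $m^*/4$. Theorem~\ref{round}, in dimension $2n$, completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Letting $\alpha$ tend to zero slowly in Theorem~\ref{main} gives a level $t=n^{o(1)}$. Part (ii) is then immediate.

For (i), the theorem shows that $M+\eps I\in(\DPS^{(t)}_n)^*$. By \cite{FF}, this is equivalent to the stated sum-of-squares property.

For (iii) in the invariant case, average the separable approximation over the group. In the Bose symmetric case, apply the theorem with a smaller accuracy $\eps'$. The approximation has weight at most $\eps'$ on the antisymmetric subspace. So $1-|x^*y|^2$ has mean at most $2\eps'$ in its decomposition, and replacing each $y$ by $x$ changes it by $O(\sqrt{\eps'})$.
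\end{proof}

\section{Concluding remarks}

At fixed accuracy in trace norm, symmetric extensions alone need a level that is a power of $n$, while the DPS hierarchy needs only level $n^{o(1)}$. The partial transpose conditions enter our proof by making all sums of squares in a vector and its conjugate available. This is what allows us to form new pseudo-random vectors from old ones with only a polylogarithmic loss of degree.

The result is asymptotic. The accuracy is fixed, and the threshold $n_0$ produced by the proof is far too large to guide computations.

We have not closed the gap to the lower bound of about $\log n$ from \cite{HNW}. It remains open whether a polylogarithmic level suffices, which would imply $\mathrm{QMA}(2)\subseteq\mathrm{EXP}$. The obstacle in our argument is Lemma~\ref{fill}. Each new tensor factor raises the length of the advice to a constant power, so we can afford only boundedly many factors. This is why the flat directions must span a space of dimension $n^{\Omega(1)}$.

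\end{document}
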